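\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{mytheorem}{Theorem}[subsection]
\newtheorem{lemma}[mytheorem]{Lemma}
\newtheorem{proposition}[mytheorem]{Proposition}
\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\FF{{\mathbb F}}\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}\def\WW{{\mathbb W}}\def\PP{{\mathbb P}}\def\Gm{{\mathbb G}_m}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cX{{\mathcal X}}
\def\fm{{\mathfrak m}}\def\fd{{\mathfrak d}}
\def\bI{{\mathbf I}}\def\bP{{\mathbf P}}\def\bQ{{\mathbf Q}}
\def\sF{{\mathsf F}}\def\sU{{\mathsf U}}\def\sB{{\mathsf B}}
\def\La{\Lambda}\def\eps{\varepsilon}\def\et{{\mathrm{\acute et}}}\def\lra{\longrightarrow}
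\DeclareMathOperator{\coh}{H}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Coker}{Coker}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ver}{Ver}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The Main Conjecture with arbitrary reduction]{On the Iwasawa Main Conjecture over function fields for abelian varieties with arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Main Conjecture for every abelian variety $A$ over a global field of characteristic $p$ and every $\ZZ_p^d$-extension with finite non-empty ramification locus. The ramified places may be supersingular or additive. The $p$-adic $L$-function is the unique bounded function approached by the values $L(A,\omega,1)$, multiplied by explicit Gauss sums, as the conductor of $\omega$ grows at the ramified places which are not good ordinary. Up to an explicit factor, it is a characteristic element for the Selmer group defined by the connected part of $A_{p^\infty}$. If the generic fibre of $A$ is not ordinary, both sides vanish.
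\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Our main results}
This paper establishes an Iwasawa Main Conjecture for abelian varieties over function fields with no hypothesis on their reduction. Let $K$ be a global field of characteristic $p$, any prime, and $A/K$ an abelian variety of dimension $g$. Let $L/K$ be a $\ZZ_p^d$-extension whose ramification locus $S$ is finite and non-empty. Put $\Gamma:=\Gal(L/K)$ and $\La:=\ZZ_p[[\Gamma]]$. Write $S=S_o\sqcup S'$, where $S_o$ consists of the places of good ordinary reduction.

Over $K$, the $p$-divisible group $A_{p^\infty}$ is an extension of an \'etale group $A^\et_{p^\infty}$ by a connected one. Let $\rho$ be the Galois representation on the Tate module of $A^\et_{p^\infty}$. We call $A$ \emph{ordinary} if $\rho$ has rank $g$. This concerns the generic fibre only, and it holds for all non-isotrivial elliptic curves.

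When $S'\neq\emptyset$, the dual $X_p(A/L)$ of the usual Selmer group need not be finitely generated. We use instead the \emph{connected Selmer group}
$$\Sel^\circ(A/L):=\Ker\Big(\coh^1_{\rm fl}(L,A_{p^\infty})\to\prod_{w\nmid S}\coh^1(L_w,A)\times\prod_{w\mid S}\coh^1(L_w,A^\et_{p^\infty})\Big).$$
It is a subgroup of $\Sel_{p^\infty}(A/L)$, and is the whole of it if $A$ has semistable ordinary reduction on $S$ (Lemma \ref{l:classical}). Let $X^\circ(A/L)$ be its Pontryagin dual. On duals we let $\La$ act by $(\lambda\phi)(x)=\phi(\lambda x)$. We write $f_M$ for a characteristic element of $M$, with $f_M=0$ if $M$ is not torsion.

On the analytic side, fix embeddings of $\bar\QQ$ into $\CC$ and $\CC_p$, and a non-trivial character $\psi$ of $\mathbb A_K/K$, of level $d_v$ at $v$. Let $\omega$ be a character of $\Gamma$ of finite order, with conductor exponents $n_v(\omega)$. For $v\in S$ choose $y_v(\omega)\in K_v^\times$ of valuation $-n_v(\omega)-d_v$ such that
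$$\omega_v(1+x)=\psi_v(y_v(\omega)x)\quad\text{whenever } v(x)\geq\max(1,n_v(\omega)/2).$$
Define $\eps(\omega,s)$ by $L(\omega,s)=\eps(\omega,s)L(\omega^{-1},1-s)$, view $\det\rho$ as an idele class character, and put
\begin{equation}\label{e:fudge}
*_{A,S,\omega}:=\eps(\omega,1)^{-g}\prod_{v\in S}\det\rho\big(y_v(\omega)\big)\,\Xi_v(\omega).
\end{equation}
Here $\Xi_v(\omega)=1$ unless $v\in S_o$ and $n_v(\omega)=0$. In that case
$$\Xi_v(\omega):=\prod_{i=1}^g\frac{1-\alpha_{i,v}^{-1}\,\omega([v])^{-1}}{1-\alpha_{i,v}\,\omega([v])/q_v},$$
where $[v]$ is the arithmetic Frobenius, $q_v$ is the order of the residue field and the $\alpha_{i,v}$ are the eigenvalues of $\rho([v])$.

Finally, let $\Phi_v$ be the component group at $v$ and put
$$\cM:=\Coker\Big(A(L)[p^\infty]\lra\bigoplus_{v\in S}A^\et_{p^\infty}(L\otimes_KK_v)\oplus\bigoplus_{v\notin S}\Phi_v(L\otimes_KK_v)[p^\infty]\Big),$$
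with $\Phi_v$ viewed as an unramified Galois module. The dual of $\cM$ is a finitely generated torsion $\La$-module. For ordinary $A$, let $h_v$ be the order of vanishing at $v$ of the Hasse invariant of the N\'eron model, and put $h:=\sum_{v\notin S}h_v\log_pq_v$.

\begin{theorem}\label{t:main}
There is a unique $\cL_{A/L}\in\QQ_p(\zeta_p)\otimes\La$ with the following property: for every $N$ there is an $n$ such that
\begin{equation}\label{e:interp}
\omega(\cL_{A/L})\equiv *_{A,S,\omega}\cdot L_S(A,\omega,1)\pmod{p^N}
\end{equation}
whenever $n_v(\omega)\geq n$ for all $v\in S'$. Moreover:
\begin{enumerate}
\item if $A$ is ordinary, then $X^\circ(A/L)$ is finitely generated over $\La$ and
\begin{equation}\label{e:imc}
\cL_{A/L}\equiv(\zeta_p-1)^{-h}f_{\cM^\vee}\cdot f_{X^\circ(A/L)}\mod\La[\zeta_p]^\times;
\end{equation}
\item if $A$ is not ordinary, then $X^\circ(A/L)$ has infinite rank and $\cL_{A/L}=0$.
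\end{enumerate}
\end{theorem}

If $S'=\emptyset$, then \eqref{e:interp} is an equality for all $\omega$ and $X^\circ(A/L)=X_p(A/L)$. If $S'\ne\emptyset$, we claim interpolation only in the limit. This is enough to determine $\cL_{A/L}$, and to obtain exact information on $L$-values.

\begin{Corollary}\label{c:main}
\begin{enumerate}
\item If $A$ has good ordinary reduction outside $S$ and $L$ contains the constant $\ZZ_p$-extension $K_\infty^{(p)}$, then $\cL_{A/L}\neq0$.
\item Let $d=1$ and let $X^\circ(A/L)$ be torsion. Let $\mu,\lambda$ be the Iwasawa invariants of the right side of \eqref{e:imc}. Then for $\omega$ of order $p^m$, $m\gg0$,
$$\ord_pL_S(A,\omega,1)=g\ord_p\eps(\omega,1)+\mu+\frac{\lambda}{p^{m-1}(p-1)}.$$
In particular $A(L)$ has finite rank.
\end{enumerate}
\end{Corollary}

\subsubsection{Earlier work}
Lai, Longhi, Tan and Trihan \cite[Theorem 1.1]{LLTT} proved the Main Conjecture for constant ordinary $A$, and for semistable $A$ over $K_\infty^{(p)}$. For ramified $L/K$, their first case is the instance $S'=\emptyset$, $h=0$, $f_{\cM^\vee}=1$ of Theorem \ref{t:main}. Trihan and Vauclair \cite{TV} extended the second case to unramified $p$-adic Lie extensions. For ordinary elliptic curves, Tan \cite{Tan} constructed a $p$-adic $L$-function when every ramified place is good ordinary or multiplicative. Tan, Trihan and Tsoi \cite{TTT} proved the corresponding conjecture for semistable curves, under a hypothesis on $\mu$-invariants. In all these works the reduction at the ramified places is ordinary.

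At finite level, Burns, Kakde and Kim \cite{BKK} refined the work of Kato and Trihan \cite{KT} to an equivariant formula. Assuming finiteness of Tate--Shafarevich groups, they prove it in full for semistable $A$ and tame extensions, and they announce work on ordinary $A$. Weakly ramified extensions are studied in \cite{KTTT}. The definition of $\Sel^\circ$ follows Greenberg's local condition \cite{Gr}, with the filtration taken from the generic fibre.

\subsection{A closer look at our results}
\subsubsection{The algebraic side}
We adjoin the constant $\ZZ_p$-extension to a finite layer of $L/K$. Section \ref{s:finite} computes the determinant of the Selmer complex whose local conditions are the small cohomologically trivial groups of points introduced in \cite{KT}. Such groups cannot be chosen compatibly along $L$. However, the points of a very ramified twist of $A$ are close to the origin, so their Kummer classes almost come from the connected part. In Section \ref{s:local} we deduce that the two Selmer complexes have almost the same determinant, up to local factors $b_v(\omega)$. The effect of non-ordinary ramified places on $\mu$-invariants was studied earlier in \cite{TTTmu}.

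\subsubsection{The analytic side}
It remains to recognise Gauss sums in the $b_v(\omega)$. The $L$-function of $\rho$ has no functional equation in general. Section \ref{s:afe} shows that it acquires one asymptotically under very ramified twists. This is a $p$-adic version of Deligne's twisting formula \cite[Lemme 4.16]{De} for representations with infinite monodromy, and we prove it by deformation to Artin representations. In Section \ref{s:proof} it determines $b_v(\omega)$ in one global situation. Since $b_v(\omega)$ is local, the theorem follows in all of them.

\section{Settings}

\subsection{Coefficients}
Degrees are taken over $\FF_p$, so $q_v=p^{\deg v}$, and $\ord$ is the valuation with $\ord p=1$. The reciprocity map sends uniformizers to arithmetic Frobenius elements. Let $C$ be the curve of $K$, of genus $\kappa$ over $\FF_q$. Let $\cA$ be the N\'eron model and $\delta:=-\deg\Lie(\cA)$. At a place $v$, with uniformizer $t$, we fix coordinates on the formal group $\hat A$ of $\cA$. Then $[p](x)=\Ver(x_1^p,\dots,x_g^p)$. If $\mathbf h_v$ is the linear part of $\Ver$, then $h_v=v(\det\mathbf h_v)$. This is finite exactly when $A$ is ordinary, and then
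\begin{equation}\label{e:hasse}
\sum_vh_v\deg v=(p-1)\delta.
\end{equation}

Let $\Gamma_0$ be the Galois group of the $\ZZ_p$-extension of $\FF_p$, generated by the Frobenius $u$. Until \S\ref{su:end}, $S$ is any finite non-empty set of places, $G$ is a finite abelian $p$-group, and $\Psi\colon G_K\to G$ is a homomorphism unramified outside $S$, not necessarily onto. Let $F$ be the corresponding Galois algebra, $F_m:=F\otimes_{\FF_p}\FF_{p^{p^m}}$, and $R:=\ZZ_p[G][[\Gamma_0]]$, with maximal ideal $\fm$. Define $\tilde\Psi\colon G_K\to R^\times$ by $\tilde\Psi([v])=\Psi([v])u^{\deg v}$.

A character $\omega$ of $G$ gives a map $R[\zeta_p]\to\La_\omega:=\ZZ_p[\zeta_p,\omega][[\Gamma_0]]$. We give $\La_\omega$ the Gauss norm $\|\cdot\|=p^{-\ord}$. Let $\KK_\omega$ be its completed fraction field, with valuation ring $\WW_\omega$. A subscript $\omega$ denotes completed base change to $\La_\omega$, and $O(p^N)$ denotes an element of norm at most $p^{-N}$. Functions of $s$ are viewed as functions of $u$ through $p^{-s}=u/p$. We write for instance $L_S(A,\omega;u)$, so that $u=1$ corresponds to $s=1$.

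\subsection{Determinants}
By a \emph{free} module we mean the $\fm$-adic completion of a free module of any rank. A derived complete complex $\cC$ with bounded reduction $\cC/\fm$ is represented by a complex of free modules of ranks $\dim\coh^i(\cC/\fm)$. Morphisms between such complexes are represented by chain maps.

A map of free modules is \emph{compact} if its image modulo $p^k$ is finitely generated for every $k$. It is then a $p$-adic limit of maps of finite rank. Operators of the form $1+\text{compact}$ have a determinant, which is multiplicative and commutes with base change; over $\KK_\omega$ it is that of \cite{Se62}. A map $\alpha$ is \emph{Fredholm} if its reduction modulo $\fm$ has finite kernel and cokernel. Its index is the difference $\dim\Ker-\dim\Coker$ of this reduction. If the index is zero, there is an isomorphism $\bar\alpha$ with $\alpha-\bar\alpha$ of finite rank.

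If $\cC$ is perfect and becomes acyclic over the total ring of fractions of $R$, its determinant is a principal fractional ideal. We let $c(\cC)$ be a generator, normalised so that a complex $\alpha\colon X\to Y$ in degrees $1,2$ has $c=\det(\bar\alpha^{-1}\alpha)$. We use this last formula for every $\alpha$ of index zero.

\subsection{Selmer complexes}\label{su:sc}
Let $\Sigma$ be the union of $S$ and the bad places, and $U:=C-\Sigma$. Let $T_R$ be the inverse system of flat sheaves $A_{p^k}\otimes(R/\fm^k)(\tilde\Psi^{-1})$. Its cohomology is the inverse limit of that of $T_pA$ over the $F_m$. Put $\cH_v:=R\Gamma(K_v,T_R)$. The connected-\'etale sequence gives a triangle
$$\cH_v^\circ\lra\cH_v\lra\cH_v^\et.$$
These complexes have no $\coh^0$, and neither has $\cH^\et_{v,\omega}$ modulo a uniformizer of $\WW_\omega$, because a finite group has no universal norms in a $\ZZ_p$-tower.

For $z\in\Sigma-S$ let $\cN_z\subset\coh^1(\cH_z)$ be the inverse limit of the $p$-completions of the groups $\cA^0(O_{F_m,z})$. These are cohomologically trivial by Lang's theorem. Define
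\begin{align*}
\cX&:=\fib\Big(R\Gamma(U,T_R)\oplus\bigoplus_{z\in\Sigma-S}\cN_z[-1]\to\bigoplus_{v\in\Sigma}\cH_v\Big),\\
\cC^\circ&:=\cone\Big(\bigoplus_{v\in S}\cH^\circ_v[-1]\to\cX\Big).
\end{align*}
These commute with change of $G$. They also make sense for $G=\Gamma$, and setting $u=1$ then gives a complex $\cC^\circ_\La$ over $\La$.

\begin{lemma}\label{l:selmer}
The complex $\cC^\circ/\fm$ has cohomology in degrees $1$ and $2$ only. There is an exact sequence
$$0\lra\cM\lra\coh^1(\cC^\circ_\La\otimes^{\mathbb L}\La^\vee)\lra\Sel^\circ(A/L)\lra0.$$
\end{lemma}

\begin{proof}
Take $v\in S$. The group $\coh^0(\cC^\circ/\fm)$ vanishes because $A(K)[p]$ injects into $A_p^\et(K_v)$. By flat duality \cite[III.6.10, III.8.2]{Mi}, $\coh^2(K_v,A_p)$ maps onto $\coh^3_c(U,A_p)=A^t(K)[p]^\vee$. Since $\coh^2(K_v,A_p^\et)=0$, it follows that $\coh^3(\cC^\circ/\fm)=0$.

By Shapiro's lemma, $\cC^\circ_\La\otimes^{\mathbb L}\La^\vee$ is the fibre of a map from $R\Gamma(U_L,A_{p^\infty})$ to a sum of local complexes. The one at $v\in S$ is $R\Gamma(L\otimes K_v,A^\et_{p^\infty})$. By Kummer theory, the one at $z\in\Sigma-S$ has $\coh^0=\Phi_z(L\otimes K_z)[p^\infty]$ and $\coh^1=\coh^1(L\otimes K_z,A)[p^\infty]$. Finally, $\coh^1(U_L,A_{p^\infty})$ consists of the classes over $L$ which satisfy the Kummer conditions above $U$. The long exact sequence gives the claim.
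\end{proof}

\begin{lemma}\label{l:classical}
We have $\Sel^\circ(A/L)\subset\Sel_{p^\infty}(A/L)$, with equality if $A$ has semistable ordinary reduction on $S$.
\end{lemma}

\begin{proof}
We argue as Coates and Greenberg do in \cite{CG}. For $w\mid S$ the henselian field $L_w$ is deeply ramified, so its completion is perfect \cite[6.6.6]{GR}. An $A$-torsor coming from a connected finite subgroup has a point over this perfect field, and hence over $L_w$ by smoothness. This gives the inclusion. At a semistable ordinary place, $A(L_w)\otimes\QQ_p/\ZZ_p$ comes from the formal group, and the torsion of the formal group is connected over $K_v$. This gives equality.
\end{proof}

\section{Syntomic cohomology and finite layers}\label{s:finite}

\subsection{Small local conditions}\label{su:small}
For $v\in S$ choose a lattice $J_v\subset F\otimes K_v$ which is free over $O_v[G]$, and write $J_v^G=t^{a_v}O_v$. After scaling, we may assume that $J_vJ_v\subset tJ_v$ and that $J_v$ lies in a ball on which $\hat A$ has no torsion. Put
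$$V_v:=\varprojlim_m\hat A(J_v\otimes\FF_{p^{p^m}})\subset\coh^1(\cH_v).$$
The groups in this limit are torsion-free. Filtering by the $t^iJ_v$ shows that they are cohomologically trivial. So $V_v$ is free over $R$. Put $V:=\bigoplus_{v\in S} V_v$ and $\cC_V:=\cone(V[-2]\to\cX)$.

Suppose $J_v'\subset J_v$ is another choice with $J_vJ_v\subset J_v'$. Then $J_v/J_v'$ is cohomologically trivial, hence free over $\FF_p[G]$, and
\begin{equation}\label{e:changeJ}
V_v/V_v'\simeq(R/p)^{g(a_v'-a_v)\deg v}.
\end{equation}
Any two choices are linked by a chain of such inclusions.

\begin{proposition}\label{p:finite}
For any $A$, the complex $\cC_V$ is perfect, and $c(\cC_V)$ can be chosen so that for all characters $\omega$ of $G$
$$\omega\big(c(\cC_V)\big)=p^{\delta}q^{g(\kappa-1)}\prod_{v\in S}q_v^{ga_v}\cdot L_S(A,\omega;u).$$
\end{proposition}

\subsection{The syntomic complex}
Let $F'/K$ be a finite Galois extension with group $H$, unramified over $U$, which splits $\Psi$ and over which $A$ is semistable. Let $C'$ be its curve, $Z$ the reduced preimage of $\Sigma$, $\cA'$ the N\'eron model and $D$ the log Dieudonn\'e crystal. For an $H$-stable divisor $\fd=\sum n_ww>0$ with support $Z$, put
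$$\bP(\fd):=R\Gamma_{\rm crys}(C'^{\#}/\ZZ_p,D(-\fd)).$$
Let $V_w'\subset\cA'(\fm_w^{n_w})$ and $W_w\subset\Lie(\cA')(\fm_w^{n_w})$ be $H$-stable families of subgroups which contain the subgroups of level $2n_w$. Assume that they correspond under the canonical isomorphism between the quotients by those subgroups. Put
\begin{align*}
\bI&:=\fib\big(\bP(\fd)\to R\Gamma(C',\Lie(\cA')(-\fd))\big),\\
\bP&:=\fib\Big(\bP(\fd)\to\bigoplus_w\Lie(\cA')(\fm_w^{n_w})/W_w\Big).
\end{align*}
We use the following result of Kato and Trihan \cite[\S\S4--6, especially 5.11--5.13]{KT}. See \cite[\S6]{BKK} for its equivariant form.

\begin{mytheorem}[Kato--Trihan]\label{t:KT}
Let $\iota\colon\bI\to\bP$ be the natural map and $\varphi\colon\bI\to\bP$ the divided Frobenius. In $D(\ZZ_p[H])$, the fibre of $\iota-\varphi$ is the Selmer complex of $T_pA$ over $C'-Z$ with local conditions $V'_w$. After inverting $p$, the complex $\bP$ computes the compactly supported rigid cohomology of $D$ on $C'-Z$, and $p\varphi\iota^{-1}$ is its Frobenius.
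\end{mytheorem}

Frobenius pulls $\cO(-\fd)$ back to $\cO(-p\fd)$, so by construction $\varphi$ factors through $\bP(p\fd)\to\bP$. When the ramification is wild, $\bI$ and $\bP$ need not be perfect. The next lemma makes up for this.

\begin{lemma}\label{l:sandwich}
There is a constant $c$ such that, for all $\fd$, the map $\bP(\fd+cZ)\to\bP(\fd)$ factors through a perfect complex of $\ZZ_p[H]$-modules.
\end{lemma}

\begin{proof}
We must show that the map vanishes in the quotient $\mathcal D$ of $D^b(\ZZ_p[H])$ by the perfect complexes. Choose a function on $C'-Z$ of trace $1$, with poles bounded by $c_0Z$. As in Higman's criterion, it gives a factorization
$$\mathcal G(-c_0Z)\lra\FF_p[H]\otimes\mathcal G\lra\mathcal G$$
of the inclusion, for every equivariant vector bundle $\mathcal G$. So this inclusion induces zero on $R\Gamma$ in $\mathcal D$.

Now $\bP(\fd)/p$ is the cohomology of a de Rham complex with two such terms. Hence $\bP(\fd+2c_0Z)\to\bP(\fd)/p$ vanishes in $\mathcal D$, and so $\bP(\fd+2c_0Z)\to\bP(\fd)$ is divisible by $p$ there. All morphisms of $\mathcal D$ are killed by $|H|$. We may therefore take $c=2c_0\ord|H|$.
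\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{p:finite}}]
By \eqref{e:changeJ}, the assertion does not depend on the $J_v$.

Let $z\in\Sigma-S$ and $J_z=t^aO_{F,z}$. Filter $\cA^0$ by its formal group and by the unipotent, toric and abelian parts of its special fibre. This shows that $\cN_z/V_z$ is perfect, with determinant
$$q_z^{g(a-1)+g_u}\prod_\alpha\big(1-\alpha^{-1}\tilde\Psi([z])\big).$$
Here $g_u$ is the unipotent dimension, and $\alpha$ runs over the unit roots of the abelian part. Up to $R^\times$, this is $q_z^{ga}$ times the inverse of the Euler factor at $z$. We may thus assume $S=\Sigma$.

Choose free $O_v[H]$-lattices $J_v'\subset O_{F',v}$, and let $a$ be large. Take $\fd$ to be the pull-back of $a\Sigma$. Above $v$ take $V'=\hat A(t^aJ_v')$ and $W=\Lie(\cA)\otimes t^aJ_v'$. These satisfy the hypotheses of Theorem \ref{t:KT}. Moreover $W$ contains the sections of $\Lie(\cA')(-\fd-c_1Z)$, with $c_1$ independent of $a$. So $\varphi$ factors through $\bP(p\fd)\to\bP(\fd+c_1Z)$. By Lemma \ref{l:sandwich}, for large $a$ it factors as $\bI\xrightarrow{x}\bQ\xrightarrow{y}\bP$ with $\bQ$ perfect.

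Put $\bQ':=\fib((\iota,-y)\colon\bI\oplus\bQ\to\bP)$. Let $\iota'\colon\bQ'\to\bQ$ be the projection and $\varphi':=x\circ\mathrm{pr}_\bI$. Then $\cone(\iota')\simeq\cone(\iota)=R\Gamma(C,\mathcal W)$, where $\mathcal W$ is the locally free $\cO_C[H]$-module defined by $W$. So $\bQ'$ is perfect. Over $\ZZ_p[H][[\Gamma_0]]$, both $\iota-u\varphi$ and $\iota'-u\varphi'$ have the same fibre as
$$\begin{pmatrix}\iota&-y\\-ux&1\end{pmatrix}\colon\bI\oplus\bQ\lra\bP\oplus\bQ.$$

Extension of constants replaces $\varphi$ by $u\varphi$, as in \cite{LLTT}. Apply Theorem \ref{t:KT} over each layer of the constant extension and descend along $H\to G$. We find that $\cC_V$ and $\fib(\iota'-u\varphi')\otimes^{\mathbb L}R$ are isomorphic modulo $u^{p^m}-1$ for all $m$. Hence both are perfect, and by compactness they are isomorphic. It follows that
$$c(\cC_V)=c\big(\fib(\iota')\otimes^{\mathbb L} R\big)\cdot\prod_i\det\big(1-u\varphi'\iota'^{-1}\mid\coh^i(\bQ)\otimes_{\ZZ_p[H]}\QQ_p[G]\big)^{(-1)^{i+1}}.$$
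The operators $\varphi'\iota'^{-1}=x\iota^{-1}y$ and $\varphi\iota^{-1}=yx\iota^{-1}$ give the same determinants. So the product is the $L$-function, by the trace formula in rigid cohomology. Since $\FF_p[G]$ is local, the first factor is $p^{-\chi(\mathcal W^H)}$, where $\mathcal W^H=\Lie(\cA)(-\sum a_vv)$. Riemann--Roch completes the proof.
\end{proof}

\section{Kummer and connected conditions}\label{s:local}

In this section, ``$n_v(\omega)$ large'' refers to a bound which depends only on $A/K_v$ and on the stated constants. It never depends on $G$, $\Psi$ or $J_v$.

\subsection{Points of very ramified twists}
Let $F_\omega/K_v$ be the cyclic extension cut out by a ramified $\omega$, and $\sigma$ an automorphism of order $p$. Its upper breaks $f_1<\dots<f_r=n_v(\omega)-1$ satisfy $f_{i+1}\geq pf_i$. So the lower break of $\sigma$ is at least $p^{r-2}f_r$, and
\begin{equation}\label{e:sigma}
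\sigma x\equiv x\pmod{t^jO_{F_\omega}}\quad\text{for }x\in O_{F_\omega},\qquad j:=\lfloor(n_v(\omega)-1)/p^2\rfloor.
\end{equation}
This persists after extension of constants. Put $\mathrm N:=1+\sigma+\dots+\sigma^{p-1}$.

\begin{lemma}\label{l:close}
Let $A$ be ordinary and fix $N$. Let $n_v(\omega)$ be large. If the class of $x\in V_{v,\omega}$ in $\coh^1(\cH_{v,\omega})$ is divisible by $p^k$, then its image in $\coh^1(\cH^\et_{v,\omega})$ is divisible by $p^{k+N}$.
\end{lemma}

\begin{proof}
Let $B/K_v$ be the twist of $A\otimes\ZZ[\zeta_p,\omega]$ by $\omega^{-1}$. Let $\mathbf B$ be the inverse limit of its $p$-completed groups of points in the constant tower. By Kummer theory $\coh^1(\cH_{v,\omega})/\mathbf B$ has no $p$-torsion. So $x=p^ky$ with $y\in\mathbf B$.

A point of $B$ is a tuple of points $P$ of $A$ with $\mathrm NP=0$, and hence $pP=\sum_i(P-\sigma^iP)$. Subtraction on $A$, like any morphism of projective varieties, is Lipschitz for the chordal metrics on $\bar K_v$-points. By \eqref{e:sigma}, $pP$ therefore lies in any given ball around $0$ once $n_v(\omega)$ is large.

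The isogeny $\Ver^{N+1}$ is \'etale with kernel $A^\et_{p^{N+1}}$. On a small ball it has a section which is a Galois-equivariant homomorphism. So $py$ dies in $\coh^1(\cH^\et_{v,\omega}/p^{N+1})$. As $\coh^1(\cH^\et_{v,\omega})$ has no $p$-torsion, the image of $y$ is divisible by $p^N$.
\end{proof}

Let $\ell_v(\omega)$ be the valuation of the Fitting ideal of the torsion submodule of $\big(\coh^1(\cH_{v,\omega})/V_{v,\omega}\big)\otimes\WW_\omega$.

\begin{lemma}\label{l:volume}
Let $A$ be arbitrary and fix an integer $h'\leq h_v$, where $h_v=\infty$ if $A$ is not ordinary. If $n_v(\omega)$ is large, then
$$\ell_v(\omega)\geq\Big(ga_v-\frac{g\,n_v(\omega)}2+\frac{h'}{p-1}\Big)\deg v.$$
\end{lemma}

\begin{proof}
By \eqref{e:changeJ} we are free to change $J_v$. We may then assume $G=\Gal(F_\omega/K_v)$. Put $F_1:=F_\omega^\sigma$ and $\phi:=|G|(1-1/p)$. We have $\La_\omega\simeq R^{\mathrm N=0}$ as $R$-modules. This identifies $\coh^1(\cH_{v,\omega})$ and $V_{v,\omega}$ with the kernels of $\mathrm N$ on $\coh^1(\cH_v)$ and $V_v$.

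Fix $b\geq1$ with $pb\geq h'$, and assume $J_v\subset t^bO_{F_\omega}$. The lattice $\mathfrak L:=t^{pb}\mathbf h_vO_v^g+t^{2pb}O_v^g$ has colength at least $gpb+h'$ in $O_v^g$. For $x\in\hat A(t^bO_{F_\omega})$, let $x'$ be the vector of the norms to $F_1$ of the coordinates of $x$. By \eqref{e:sigma},
$$\mathrm Nx\equiv[p](x)\equiv\Ver(x')\pmod{t^j}.$$
If $j\geq2pb$, it follows that $\mathrm N$ maps $\hat A(t^bO_{F_\omega})$ into the subgroup with coordinates in $\mathfrak L\otimes O_{F_1}$. Let $Y$ and $Y_1$ be the inverse limits of these two groups in the constant tower. Since $\mathrm NV_v=V_v^\sigma$, taking $\mu$-invariants over $\ZZ_p[[\Gamma_0]]$ gives
$$\phi\,\ell_v(\omega)\geq\mu(Y^{\mathrm N=0}/V_v^{\mathrm N=0})\geq\mu(Y/V_v)-\mu(Y_1/V_v^\sigma).$$

The last two invariants are the $\FF_p$-dimensions of the corresponding quotients of lattices. Let $x_0$ generate $J_v$. The group determinant of a $p$-group in characteristic $p$ is a power of the sum of its variables, so $J_v$ has discriminant $(\Tr x_0)^{2|G|}$. The same argument applies to $J_v^\sigma$. Let $\Delta$ and $\Delta_1$ be the valuations of the discriminants of $F_\omega$ and $F_1$. Then
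\begin{align*}
\mu(Y/V_v)&=\big(ga_v|G|-g\Delta/2-gb|G|\big)\deg v,\\
\mu(Y_1/V_v^\sigma)&\leq\big(ga_v|G|/p-g\Delta_1/2-(gpb+h')|G|/p\big)\deg v.
\end{align*}
The conductor-discriminant formula gives $\Delta-\Delta_1=\phi\,n_v(\omega)$. Subtract, and divide by $\phi$.
\end{proof}

\subsection{The local determinants}\label{su:bv}
Let $A$ be ordinary. Until \S\ref{su:end} we allow any partition $S=S_o\sqcup S'$ in which the places of $S_o$ are good ordinary. We drop $v$ from the notation when possible.

Represent $\cH^\circ$ by free modules $M^1\to M^2$ and $\cH^\et$ by free modules $E^0\to E^1$, with $M^2$ and $E^0$ of finite rank. Then $\cH$ is represented by
$$E^0\xrightarrow{d}M^1\oplus E^1\xrightarrow{d}M^2.$$
Lift the Kummer map to a map $(\pi,e)\colon V_v\to M^1\oplus E^1$ with values in the cocycles. If $v\in S_o$, the classes of the formal group come from $\cH^\circ$, and we take $e=0$. In all cases $e$ is compact. Indeed $\Ver^k$ is \'etale, so a smaller $V_v'$ dies in $\coh^1(\cH^\et/p^k)$, and $V_v/V_v'$ is finitely generated.

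Let $v\in S'$ and let $n_v(\omega)$ be large. Some element of inertia acts trivially on $A_{p^2}(\bar K_v)$ and $A^t_{p^2}(\bar K_v)$, and is sent by $\omega$ to a primitive $p$th root of unity. Hence $p$ kills $\coh^0(K_v,\rho\otimes\La_\omega^\vee)$ and, by local duality, $\coh^2(\cH^\circ_\omega)$. So over $\La_\omega[1/p]$ we can choose a retraction $r$ of $E^0\to E^1$ and a section $s$ of $M^1\to M^2$, both of norm at most $p$. Put
$$(\pi_\omega,e_\omega):=(\pi,e)-d\circ r\circ e,\qquad\sB_\omega:=(\pi_\omega,s)\colon V_v\oplus M^2\lra M^1.$$
For $v\in S_o$ and any $\omega$, put $(\pi_\omega,e_\omega):=(\pi,0)$ and define $\sB_\omega$ with any section $s$ over $\WW_\omega$. At every place, sections over $\WW_\omega$ exist because $\coh^2(\cH^\circ)$ is finitely generated over $\ZZ_p$.

Call $v$ \emph{regular} if $(\pi,0)\colon V_v\oplus M^2\to M^1$ is Fredholm of index zero. In that case choose an isomorphism $\bar\pi$ over $R$ which differs from $(\pi,0)$ by a map of finite rank, and put
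$$b_v(\omega):=\det(\bar\pi^{-1}\sB_\omega).$$
This construction involves only $A/K_v$ and the restriction of $\tilde\Psi$ to $G_{K_v}$. For $v\in S_o$ it involves $A$ only through its formal group.

\begin{lemma}\label{l:bv}
Let $v\in S'$ and $N\geq2$, and let $n_v(\omega)$ be large. Over $\KK_\omega$ we have
$$\|e_\omega x\|\leq p^{-N}\|\pi_\omega x\|\leq p^{1-N}\|\sB_\omega(x,y)\|.$$
If $v$ is regular, then $b_v(\omega)\in\La_\omega[1/p]$ and $\ord b_v(\omega)\geq\ell_v(\omega)$.
\end{lemma}

\begin{proof}
Let $|x|$ be the norm of $(\pi x,ex)$ modulo $dE^0$. Apply Lemma \ref{l:close} with $N+2$ in place of $N$, and extend it to $\KK_\omega$ by localization and continuity. As $e_\omega=(1-dr)e$, this gives $\|e_\omega x\|\leq p^{-N}|x|$. The map $E^0\to E^1$ is injective modulo a uniformizer, so it is isometric. It follows that $\|\pi_\omega x\|=|x|$, which proves the first inequality.

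Next, $y=d\sB_\omega(x,y)+de_\omega x$ and $\pi_\omega x=\sB_\omega(x,y)-sy$. Hence
$$\|\pi_\omega x\|\leq\max\big(p\|\sB_\omega(x,y)\|,\ p^{1-N}\|\pi_\omega x\|\big),$$
which proves the second.

The map $\sB_\omega-\bar\pi$ has finite rank over $\La_\omega[1/p]$, so $b_v(\omega)$ lies in this ring. By row and column operations, $b_v(\omega)$ generates the Fitting ideal over $\WW_\omega$ of the cokernel of $(1-sd)\pi_\omega\colon V_v\to\Ker(M^1\to M^2)$. By the estimates above, this map is injective and takes integral values on $\{x:|x|\leq1\}$. Hence $\ord b_v(\omega)\geq\ell_v(\omega)$.
\end{proof}

\subsection{Comparison of the two Selmer complexes}\label{su:compare}
Let $A$ be arbitrary for the moment. By Proposition \ref{p:finite}, $\cX$ is represented by free modules $P^1\to P^2\to P^3$ with $P^1,P^3$ of finite rank. By duality, $\coh^3(\cX)$ is finitely generated over $\ZZ_p$. So there is a map $i\colon P^3\to P^2$ such that $\xi:=\det(d\circ i)$ is a monic polynomial in $u$. Put $Q:=P^1\oplus P^3$, mapping to $P^2$ by $(d,i)$. Then
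\begin{equation}\label{e:VQ}
V\oplus Q\lra P^2
\end{equation}
has index zero and determinant $\xi\,c(\cC_V)$. In particular it is injective over every $\KK_\omega$.

Now let $A$ be ordinary, and let $M^i,E^i,\pi,\dots$ denote sums over $S$.

\begin{proposition}\label{p:compare}
\begin{enumerate}
\item Suppose that $\cC^\circ$ is perfect with Euler characteristic zero, and that some $\omega$ has $n_v(\omega)$ large for all $v\in S'$. Then every $v\in S$ is regular.
\item Suppose that every $v\in S$ is regular. Then $\cC^\circ$ is perfect with Euler characteristic zero. There is a $w\in R^\times$ such that, for each $N$,
$$\omega\big(c(\cC_V)\big)=\omega(w)\Big(\omega\big(c(\cC^\circ)\big)+O(p^N)\Big)\prod_{v\in S}b_v(\omega)$$
whenever $n_v(\omega)$ is large for all $v\in S'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(k^\circ,k^\et)\colon M^1\oplus E^1\to P^2$ be the middle component of the chain map $\bigoplus\cH_v[-1]\to\cX$. Consider the maps
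\begin{align*}
\alpha&\colon M^1\oplus Q\to P^2\oplus M^2,& (m,z)&\mapsto(k^\circ m+(d,i)z,\ dm),\\
\beta&\colon V\oplus M^2\oplus Q\to P^2\oplus M^2,& (x,y,z)&\mapsto(k^\circ\pi x+k^\et ex+(d,i)z,\ y).
\end{align*}
Thus $\beta$ is the sum of \eqref{e:VQ} and an identity map. Since $e$ is compact, $\beta$ differs from $\alpha\circ((\pi,0)\oplus1)$ by a compact map. So $\alpha$ is Fredholm of index zero if and only if $(\pi,0)$ is.

The complex $\cC^\circ$ is $M^1\oplus P^1\to P^2\oplus M^2\to P^3$, and its last map is onto by Lemma \ref{l:selmer}. Hence it is perfect with Euler characteristic zero exactly when $\alpha$ has index zero. The determinant of $\alpha$ is then $\xi\,c(\cC^\circ)$.

In case (1), the local maps $(\pi,0)$ are therefore Fredholm, and their indices add up to zero. Each local $\sB_\omega$ is injective, by Lemma \ref{l:bv} and the injectivity of \eqref{e:VQ}. So each index is $\leq0$, and all of them vanish.

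In case (2), the determinant of $(\bar\alpha\circ(\bar\pi\oplus1))^{-1}\beta$ is $\xi\,c(\cC_V)$ up to a unit of $R$. We compute it over $\KK_\omega$, where $\sB_\omega$ is injective of index zero and hence invertible. Let $\eta\colon M^1\to P^2\oplus M^2$ be $(k^\et,d)\circ e_\omega\circ\mathrm{pr}_V\circ\sB_\omega^{-1}$. It is compact, and of norm at most $p^{-N}$ by Lemma \ref{l:bv} applied with $N+1$. Since $d\pi_\omega+de_\omega=0$, the operator $(\alpha+\eta)\circ(\sB_\omega\oplus1)$ is
$$(x,y,z)\longmapsto(k^\circ\pi_\omega x+k^\et e_\omega x+k^\circ sy+(d,i)z,\ y).$$
The map $(k^\circ,k^\et)\circ d$ on $E^0$ factors through $d\colon P^1\to P^2$. So this operator is obtained from $\beta$ by one column operation and one row operation, both unipotent of finite rank. The determinant we want is thus
$$\det\big(\bar\alpha^{-1}(\alpha+\eta)\big)\prod_vb_v(\omega)=\big(\xi\,\omega(c(\cC^\circ))+O(p^N)\big)\prod_vb_v(\omega).$$
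Divide by $\xi$, which has norm one.
\end{proof}

\section{An asymptotic functional equation}\label{s:afe}

\subsection{Dwork's trace formula}
Let $k$ be a finite field and $\Pi:=\pi_1(\mathbb G_{m,k})$. For a $p$-adic representation $\tau$ of the fundamental group of a curve, put
$$Z(\tau,X):=\prod_x\det(1-X^{\deg x}\tau([x]))^{-1}.$$
It converges on $|X|\leq1$, with integral coefficients and constant term $1$.

Let $\cO$ be the ring of integers of a finite extension of $\QQ_p$, enlarged when necessary. Put $\cB:=\cO\otimes_{\ZZ_p}W(k)\langle t^{\pm1}\rangle$, with the $\cO$-linear Frobenius $t\mapsto t^p$, and let $\cB^\dagger$ be its overconvergent subring. A square matrix $\sF$ over $\cB$ defines a Frobenius module, and hence an Euler product $Z(\sF,X)$. Invertible matrices, up to change of basis, correspond to representations of $\Pi$ over $\cO$ \cite[4.1.1]{Ka}. This correspondence is exact and preserves $Z$. It also holds over $\cO/p^N$ and $\cO[[T]]$. Put $\sU(\sum c_nt^n):=\sum\mathrm{Frob}^{-1}(c_{pn})t^n$. For overconvergent $\sF$, Dwork's trace formula (see \cite{Wa}) reads
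$$Z(\sF,X)=\det(1-X\sU\sF)/\det(1-pX\sU\sF),$$
where the determinants are $\cO$-linear and lie in $1+X\cO\langle X\rangle$.

Let $\omega$ be a character of $\Pi$ of $p$-power order, with Swan conductors $f_0,f_\infty>0$. Put $\mathrm w(n):=\max(-n/f_0,n/f_\infty)$. The Artin--Hasse splitting function $a_\omega=\sum a_nt^n$ is a Frobenius matrix for $\omega$, and satisfies $\ord a_n\geq\mathrm w(n)/(p-1)$; see \cite{LW} or \cite[\S5.2]{KM}.

A Gauss sum for a character of $p$-power order lies in $\ZZ[\mu_{p^\infty}]$, where $p$ is totally ramified. Its valuation can therefore be read off from its complex absolute value. This gives
$$\ord\eps(\omega;u)=-[k:\FF_p](f_0+f_\infty)/2.$$

Fix a sequence of such characters with $f_0,f_\infty\to\infty$, and a non-principal ultrafilter. Consider bounded sequences in the Gauss completion of $\CC_p(u)$, modulo those which tend to zero along the ultrafilter. They form a complete valued field $\mathbf K$. We write $\lim_\omega$ for the class of a sequence.

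\begin{lemma}\label{l:hodge}
Let $\sF=\diag(1_r,p\cdot1_{r'})\,\sF'$, where $\sF'\in\GL_{r+r'}(\cB^\dagger)$ is block diagonal modulo the maximal ideal of $\cO$. Then
$$Z^\natural(\sF):=\lim_\omega\ \eps(\omega;u)^{-r}Z(a_\omega\sF,u/p)$$
exists and has norm at most $1$. If $\sF'$ is replaced by a polynomial $\sF'(T)$ over $\cB^\dagger$ with constant term $\sF'$, then on $|T|<1$ the function $Z^\natural$ is a power series with integral coefficients in $\mathbf K$.
\end{lemma}

\begin{proof}
The denominator of the trace formula has norm one, so we must bound $\det(1-u\sU a_\omega\sF/p)$. By cyclicity we may move the diagonal factor to the right of $\sF'$. Restrict scalars from $W(k)$ to $\ZZ_p$, so that the first block has size $r_1:=r[k:\FF_p]$.

For $*=0,\infty$ put $\varrho_*:=1/((p-1)(f_*+1/f_*))$. For $j=1,p$ let $\mathbf E_j$ be the Banach space of vector-valued functions on the annulus $-j\varrho_\infty\leq\ord t\leq j\varrho_0$. Then $\sU a_\omega\colon\mathbf E_1\to\mathbf E_p$ has norm at most $1$. By Hadamard's inequality, the determinant has valuation at least
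\begin{equation}\label{e:hadamard}
-\sum_x\big(1-\ord_{\mathbf E_1}(\sF x)+\ord_{\mathbf E_p}(x)\big)_+
\end{equation}
for any orthogonal basis $\{x\}$ of $\mathbf E_p$.

Let a bar denote reduction modulo the maximal ideal. By the theory of elementary divisors, in each block there are vectors $x_i$ over $\cO[t]$, forming a basis at $t=0$, such that the orders $m_i$ at $0$ of the vectors $\bar\sF'\bar x_i$ add up to the order at $0$ of the determinant of that block of $\bar\sF'$. Choose $x_i'$ and $m_i'$ in the same way at $\infty$. That determinant is a monomial, so $\sum(m_i+m_i')=0$ in each block.

Fix a large $n_0$. The vectors $t^nx_i$ ($n<-n_0$), $t^nx_i'$ ($n>n_0$) and the standard monomial vectors with $|n|\leq n_0$ form an orthogonal basis of $\mathbf E_p$. Once $\varrho_0$ and $\varrho_\infty$ are small, $x=t^nx_i$ satisfies
$$\ord_{\mathbf E_1}(\sF'x)-\ord_{\mathbf E_p}(x)\geq\big((p-1)|n|+m_i\big)\varrho_0.$$
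The analogous bound holds at $\infty$, and for the middle vectors the left side is at least $-o(1)$. So the second block contributes $o(1)$ to the sum in \eqref{e:hadamard}, and the first contributes at most
$$r_1\frac{f_0+f_\infty}2-\sum_i\frac{m_i+m_i'}{p-1}+o(1)=-r\ord\eps(\omega;u)+o(1).$$
This proves the first claim. For $\sF'(T)$ the same bases work, uniformly on each disc $|T|\leq\theta<1$. Cauchy's estimates give the second claim.
\end{proof}

\subsection{Deformation to Artin representations}
Use the additive character attached to $dt/t$, and let $y(\omega)$ be the idele with components $y_0(\omega)$ and $y_\infty(\omega)$. For $\sF\in\GL_r(\cB^\dagger)$ with representation $\tau$, put
$$\cJ(\sF):=Z^\natural(\sF)\cdot\lim_\omega\frac{\det\tau(y(\omega))}{Z(\tau^\vee\omega^{-1},u^{-1})}\in\mathbf K.$$
The second factor has norm one, and is an integral power series along families. By Lemma \ref{l:hodge} applied to lines, $|\cJ|\leq1$ and $|\cJ(\sF_1)-\cJ(\sF_2)|\leq|\sF_1-\sF_2|$. So $\cJ$ extends by continuity to $\GL_r(\cB)$. By approximation it has the following properties.
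\begin{itemize}
\item It depends only on $\tau\otimes\QQ$ and is multiplicative in exact sequences.
\item Along a family over $\cO[[T]]$ it is an integral power series. Its derivative at $T=0$ is a linear function of the first-order deformation class in $\coh^1(\Pi,\End\tau)$.
\end{itemize}

\begin{proposition}\label{p:J}
We have $\cJ(\tau)=1$ for every representation $\tau$ of $\Pi$ over $\cO$.
\end{proposition}

\begin{proof}
\emph{Step 1: Artin representations.} Let $\tau$ have finite image. For large conductors, $\tau\omega$ has trivial Euler factors at $0$ and $\infty$, and
$$Z(\tau\omega,u/p)=\eps(\tau\omega;u)\,Z(\tau^\vee\omega^{-1},u^{-1}).$$
By the product formula and \cite[Lemme 4.16]{De}, for large conductors
\begin{equation}\label{e:deligne}
\eps(\tau\omega;u)=\eps(\omega;u)^{\dim\tau}\det\tau(y(\omega))^{-1}.
\end{equation}
So $\cJ(\tau)=1$.

\emph{Step 2: induced families.} Let $\Pi'\subset\Pi$ be open, $\chi$ a character of $\Pi'$ of finite order, and $\nu\colon\Pi'\to\ZZ_p$ a homomorphism. Along $\Ind(\chi\cdot(1+T)^\nu)$, the integral series $\cJ-1$ vanishes at $\zeta-1$ for every $\zeta\in\mu_{p^\infty}$. It is thus divisible by all the $(1+T)^{p^m}-1$, and so it is zero.

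\emph{Step 3: derivatives at Artin representations.} Let $\tau$ factor through the finite group $\Pi/\Pi_0$. To a first-order deformation, given by a cocycle $\eta$, attach the derivative of its character, $\phi(x):=\Tr(\eta(x)\tau(x))$.

We claim that the derivative of $\cJ$ depends only on $\phi$, and linearly. Decompose $\tau\otimes\QQ$ into absolutely irreducible summands. The off-diagonal blocks of $\eta$ give triangular deformations, and so contribute nothing. The derivative therefore depends only on the classes $\eta_\theta\in\coh^1(\Pi,\End\theta)$ obtained by adding the diagonal blocks of each irreducible type $\theta$. For $x_0\in\Pi_0$ we have
$$\phi(x_0x)-\phi(x)=\sum_\theta\Tr(\eta_\theta(x_0)\theta(x)).$$
This determines the restrictions of the $\eta_\theta$ to $\Pi_0$, hence the $\eta_\theta$ themselves. The claim follows.

For $x\in\Pi/\Pi_0$ let $\Pi_x$ be generated by $x$ and $\Pi_0$. The function $\nu_x:=\Tr(\eta(\cdot)\tau(x))$ is a homomorphism on $\Pi_x$, and it agrees with $\phi$ on $x\Pi_0$. Since $\phi$ is a class function,
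$$\phi=\sum_x[\Pi:\Pi_x]^{-1}\Ind_{\Pi_x}^\Pi(\nu_x\cdot1_{x\Pi_0}).$$
Now $1_{x\Pi_0}$ is a linear combination of characters of the cyclic group $\Pi_x/\Pi_0$. So $\phi$ is a linear combination of the functions $\Ind(\chi\nu)$ attached to the families of Step 2. Hence the derivative of $\cJ$ vanishes.

\emph{Step 4: all derivatives.} Let $\sF$ be arbitrary, with representation $\tau$, and fix $N$. Then $\tau/p^N$ is a quotient of the reduction of a sum $\tau_1$ of regular representations. So $\tau_1$ has a matrix $\sF_1$ which is block triangular modulo $p^N$, with diagonal blocks $\sF$ and some $\sF_2$. For any matrix $\Delta$ over $\cB$,
$$\cJ\big(\sF_1+T\diag(\Delta,0)\big)\equiv\cJ(\sF+T\Delta)\,\cJ(\sF_2)\pmod{p^N}.$$
The constant terms show that $|\cJ(\sF_2)|=1$. By Step 3, the linear term of $\cJ(\sF+T\Delta)$ is then divisible by $p^N$. As $N$ is arbitrary, it is zero.

\emph{Step 5: conclusion.} By Step 4, $\cJ(\sF+T\Delta)$ is constant on $|T|<1$. So $\cJ(\tau)$ depends only on the reduction of $\tau$. Triangular matrices lift, so it depends only on the semisimplification of the reduction. By Brauer's theorem \cite[Theorem 33]{Se77}, that semisimplification is a difference of reductions of Artin representations. Step 1 completes the proof.
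\end{proof}

\begin{mytheorem}\label{t:afe}
Let $t\colon C\to\PP^1_k$ be finite and \'etale over $\Gm$, and put $S=t^{-1}\{0,\infty\}$. Let $A$ have good ordinary reduction outside $S$. For a character $\omega$ of $\Pi$ of $p$-power order, let $\omega_K$ be its pull-back to $K$. As $f_0,f_\infty\to\infty$,
$$\eps(\omega_K;u)^{-g}\det\rho(y(\omega))\,L_S(A,\omega_K;u)-Z(\rho^\vee\omega_K,u)\,Z(\rho^\vee\omega_K^{-1},u^{-1})\lra0$$
in the Gauss norm.
\end{mytheorem}

\begin{proof}
It suffices to prove the equality in $\mathbf K$, for every sequence and ultrafilter. The Dieudonn\'e isocrystal of $A$ is overconvergent on $C-S$ \cite[\S4]{KT}, and so is its direct image on $\Gm$. As a convergent isocrystal, this direct image is an extension of a part of slope $1$ by a part of slope $0$. With $\tau:=\Ind\rho$, their Euler products are $Z(\tau^\vee,pX)$ and $Z(\tau,X)$.

Choose a basis adapted to this filtration, multiply the vectors lifting the quotient by a high power of $p$, and approximate the result by an overconvergent basis. The Frobenius matrix becomes $\diag(1,p)\sF'$, where $\sF'$ is congruent modulo $p^N$ to the direct sum of the unit-root matrices of the two parts. Apply Lemma \ref{l:hodge} to the line joining $\sF'$ to its block diagonal part, and let $N\to\infty$. By Proposition \ref{p:J},
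$$\lim_\omega\ \eps(\omega;u)^{-g\deg t}\det\tau(y(\omega))\,L_S(A,\omega_K;u)=\lim_\omega Z(\tau^\vee\omega,u)\,Z(\tau^\vee\omega^{-1},u^{-1}).$$
Finally, $\det\tau=\det\rho\cdot(\det\Ind1)^g$ on the ideles of $k(t)$. So \eqref{e:deligne} for $\Ind1$ turns the factor on the left into $\eps(\omega_K;u)^{-g}\det\rho(y(\omega))$.
\end{proof}

\section{The Iwasawa Main Conjecture}\label{s:proof}

\subsection{Stickelberger elements}
\begin{lemma}\label{l:stick}
If $A$ has good ordinary reduction outside $S$, then $\cC^\circ$ is perfect with Euler characteristic zero. Moreover $c(\cC^\circ)$ can be chosen so that for all $\omega$
$$\omega\big(c(\cC^\circ)\big)=Z(\rho^\vee\omega,u)\,Z(\rho^\vee\omega^{-1},u^{-1}),$$
with Euler products taken over $U$. This element has norm one.
\end{lemma}

\begin{proof}
The complex $\cC^\circ$ is an extension of $R\Gamma_c(U,\rho\otimes R(\tilde\Psi^{-1}))$ by the cohomology on $U$ of the connected part of $T_R$. By flat duality, the latter is the $R$-dual, shifted by $-3$, of $R\Gamma_c(U,\rho'\otimes R(\tilde\Psi))$. Here $\rho'$ is the analogue of $\rho$ for $A^t$, and it is isogenous to $\rho$.

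By Emerton and Kisin \cite[Corollary 1.8]{EK}, the $L$-function of a lisse sheaf of free $\ZZ_p[G]$-modules equals the alternating determinant of $1-X\,\mathrm{Frob}$ on its compactly supported cohomology, up to a unit of $\ZZ_p[G]\langle X\rangle$. Apply this with $X=u$ and $X=u^{-1}$.
\end{proof}

\subsection{The local determinants and Gauss sums}
Let $A$ be ordinary and $\varpi:=\zeta_p-1$. Let $\eps_v(\omega;u)$ be Tate's local constant for $\psi_v$ and the measure giving $O_v$ volume $1$. Then $\eps=q^{1-\kappa}\prod\eps_v$ and $\ord\eps_v=-n_v(\omega)\deg v/2$. For $v\notin S$ we have $\eps_v=\omega(\tilde\Psi([v]))^{d_v}$.

Define $\Xi_v(\omega;u)$ by replacing $\omega([v])$ with $\omega([v])u^{\deg v}$, and define $*_{A,S,\omega}(u)$ by \eqref{e:fudge} accordingly. Put
$$\beta_v(\omega):=\frac{b_v(\omega)\,\det\rho(y_v(\omega))\,\Xi_v(\omega;u)}{q_v^{ga_v}\,\varpi^{h_v\deg v}\,\eps_v(\omega;u)^g}.$$
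Changing $\psi_v$ multiplies $\beta_v(\omega)$ by the value at $\omega$ of a unit of $R$. By Lemmas \ref{l:volume} and \ref{l:bv},
\begin{equation}\label{e:integral}
\beta_v(\omega)\in\La_\omega\quad\text{if $v\in S'$ and $n_v(\omega)$ is large.}
\end{equation}
Suppose all places of $S$ are regular. Propositions \ref{p:finite} and \ref{p:compare}, together with \eqref{e:hasse}, give a $w\in R[\zeta_p]^\times$ such that
\begin{equation}\label{e:master}
\varpi^h*_{A,S,\omega}\!(u)\,L_S(A,\omega;u)=\omega(w)\Big(\omega\big(c(\cC^\circ)\big)+O(p^N)\Big)\prod_{v\in S}\beta_v(\omega)
\end{equation}
whenever the $n_v(\omega)$, $v\in S'$, are large.

\begin{proposition}\label{p:local}
\begin{enumerate}
\item If $v\in S_o$, then $v$ is regular. There is a $w_v\in R[\zeta_p]^\times$ with $\beta_v(\omega)=\omega(w_v)$ for all $\omega$.
\item Let $v\in S'$ and $N\geq1$. There is an $n$, independent of $G$ and $\Psi$, with the following property. If some $\omega$ has $n_v(\omega)\geq n$, then $v$ is regular, and there is a $w_v\in R[\zeta_p]^\times$ with $\beta_v(\omega)=\omega(w_v)+O(p^N)$ for all such $\omega$.
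\end{enumerate}
\end{proposition}

\begin{proof}
Both statements are local. So we may change the global situation, provided we keep the choices made at $v$ in \S\ref{su:bv}. Let $k$ be the residue field of $v$. By class field theory, a homomorphism $G_{k((t))}\to G$ extends uniquely to $\pi_1(\PP^1_k-\{0\})$.

(1) Formal tori are rigid, so $\hat A$ is the formal group of the constant lift of the special fibre. Take this constant variety over $k(t)$, with $S=S_o=\{0\}$. Lemma \ref{l:stick} and Proposition \ref{p:compare}(1) show that $v$ is regular, and \eqref{e:master} holds with no error term. We have $L_S(A,\omega;u)=Z(\rho\omega,u/p)Z(\rho^\vee\omega,u)$, and $\rho$ is unramified everywhere. As in \cite{LLTT}, the functional equation of $L(\omega,s)$ shows that the left side of \eqref{e:master} is the product in Lemma \ref{l:stick}. Cancel this product.

(2) Replace $K$ by $Kk$, so that $v$ is a $k$-point. Choose a function $x$ with a simple zero at $v$. Choose a function $x'$ vanishing at $v$, with poles of large order at the poles of $x$, at the zeros of $dx$, and at all places other than $v$ which are not good ordinary. Put $t:=x+x'^p$. Then $t\colon C\to\PP^1$ is \'etale over $\mathbb A^1$ and is a uniformizer at $v$. Let $S=t^{-1}\{0,\infty\}$, and let $S'$ consist of $v$ and the poles of $t$. These choices do not depend on $G$ or $\Psi$.

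Extend $\Psi|_{G_{K_v}}$ to $\PP^1-\{0\}$. Take its product with the Artin--Schreier homomorphism to $\ZZ/p$ attached to $t^f$, where $p\nmid f$ and $f$ is large in terms of $N$. Pull the result back to $K$. We get a homomorphism to $G\times\ZZ/p$ whose restriction at $v$ is the given one. At $v$ we use the given choices, with scalars extended. Fix a non-trivial character $\chi$ of $\ZZ/p$, so that $\beta_v(\omega\chi)=\beta_v(\omega)$.

The conductors of $\omega\chi$ at the poles of $t$ are those of $\chi$, and they tend to infinity with $f$. So all places of $S$ are regular, by Lemma \ref{l:stick} and Proposition \ref{p:compare}(1). Compare \eqref{e:master} for $\omega\chi$ with Theorem \ref{t:afe} and Lemma \ref{l:stick}. Above $0$ we may use the element $y_0(\omega)$ in both formulas. Above $\infty$ all the elements $y$ can be chosen independently of $\omega$, so they only contribute a constant unit. Since $\omega\chi(c(\cC^\circ))$ has norm one, we obtain a $w'\in R[\zeta_p]^\times$ such that
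\begin{equation}\label{e:product}
\prod_{z\in S}\beta_z(\omega\chi)=\omega(w')+O(p^N)\quad\text{for all $\omega$ with $n_v(\omega)\geq n$}.
\end{equation}
Here $n$ depends only on $A$, $t$ and $N$.

By (1), the factors at the zeros $z\neq v$ of $t$ are values of units of $R[\zeta_p]$. By \eqref{e:integral}, the other factors lie in $\La_\omega$. So \eqref{e:product} shows that each of them is a unit of $\La_\omega$.

Let $z$ be a pole of $t$, and $\Gamma_z$ the Galois group of the unramified $\ZZ_p$-extension of $K_z$. The local character at $z$ factors through $\ZZ/p\times\Gamma_z$. We may therefore make the choices of \S\ref{su:bv} over $\ZZ_p[\ZZ/p][[\Gamma_z]]$, for the character $\chi$, and extend scalars. Then $\beta_z(\omega\chi)$ is the image of an element of $\ZZ_p[\zeta_p][[\Gamma_z]]$ which does not depend on $\omega$. That element is a unit, because its image is. So $\beta_z(\omega\chi)$ is also the value at $\omega$ of a unit of $R[\zeta_p]$. Now \eqref{e:product} gives the claim for $\beta_v(\omega)$.
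\end{proof}

\subsection{Proof of the Main Conjecture}\label{su:end}
We return to $L/K$ and to the sets $S$, $S_o$, $S'$ of the introduction. Let $\Omega_n$ be the set of characters $\omega$ of $\Gamma$ with $n_v(\omega)\geq n$ for all $v\in S'$.

\begin{lemma}\label{l:dense}
Let $x\in\QQ_p(\zeta_p)\otimes\La$. If $\ord\omega(x)\geq N$ for all $\omega\in\Omega_n$, then $x\in p^N\La[\zeta_p]$.
\end{lemma}

\begin{proof}
For $v\in S'$ the image of $1+t^nO_v$ in $\Gamma$ is infinite. Choose $\gamma_v\neq1$ in it. Then $x':=x\prod(\gamma_v-1)$ satisfies $\ord\omega(x')\geq N$ for all $\omega$. If $x\ne0$, write $x'=\varpi^mx_0$ with $x_0$ integral and non-zero modulo $\varpi$. Send a basis of $\Gamma$ to $1,p^{k_2},\dots,p^{k_d}\in\ZZ_p$ with $0\ll k_2\ll\dots\ll k_d$. The image of $x_0$ is still non-zero modulo $\varpi$. By Weierstrass preparation, $\inf_\omega\ord\omega(x_0)=0$. So $p^N$ divides $x'$, and hence $x$.
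\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
Uniqueness follows from Lemma \ref{l:dense}. If $S'\neq\emptyset$ and $\omega\in\Omega_n$ with $n$ large, then the twist of $T_\ell A$ by $\omega$ has no inertia invariants on $S'$. So $*_{A,S,\omega}(u)L_S(A,\omega;u)$ is a Laurent polynomial in $u$, and estimates in the Gauss norm may be specialised at $u=1$. If $S'=\emptyset$, the estimates below are equalities, and may be specialised too.

(1) By Propositions \ref{p:local} and \ref{p:compare}, $\cC^\circ/\fm$ has finite cohomology and Euler characteristic zero. By Lemma \ref{l:selmer}, the complex $\cC^\circ$ over $\ZZ_p[[\Gamma\times\Gamma_0]]$ is thus given by a square matrix in degrees $1$ and $2$. Let $c^\circ\in\La$ be its determinant at $u=1$. The dual of $\coh^1(\cC_\La^\circ\otimes^{\mathbb L}\La^\vee)$ is the cokernel of the transposed matrix. So by the same lemma $X^\circ(A/L)$ is finitely generated, and
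$$c^\circ\equiv f_{\cM^\vee}\cdot f_{X^\circ(A/L)}\mod\La^\times.$$

Fix $N$. By \eqref{e:master} and Proposition \ref{p:local}, there is an $n$ with the following property. For every finite quotient $G$ of $\Gamma$, some $w\in\La[\zeta_p]^\times$ satisfies
$$\varpi^h*_{A,S,\omega}L_S(A,\omega,1)\equiv\omega(wc^\circ)\pmod{p^N}$$
for all $\omega\in\Omega_n$ which factor through $G$. The sets of such $w$ are compact and decrease as $G$ grows. So a single $w_N$ works for all $\omega\in\Omega_n$.

By Lemma \ref{l:dense}, $w_{N'}c^\circ\equiv w_Nc^\circ\pmod{p^N}$ for $N'\geq N$. Let $w_\infty$ be an accumulation point of the $w_N$. Then $w_\infty c^\circ\equiv w_Nc^\circ\pmod{p^N}$ for all $N$. Hence $\cL_{A/L}:=\varpi^{-h}w_\infty c^\circ$ satisfies \eqref{e:interp} and \eqref{e:imc}.

(2) Here $S=S'$. Over $\WW_\omega$, the injective map \eqref{e:VQ} extends to the saturation of $V$ in $\bigoplus\coh^1(\cH_v)$. So $\ord\omega(c(\cC_V))\geq\sum_{v\in S}\ell_v(\omega)$. In Lemma \ref{l:volume} we may take $h'$ as large as we like. Proposition \ref{p:finite} then shows that $\eps(\omega;u)^{-g}L_S(A,\omega;u)$ tends to zero as the conductors grow. Thus $\cL_{A/L}=0$ satisfies \eqref{e:interp}.

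The quotient of the connected part of $A_p$ by its multiplicative subgroup is a non-zero successive extension of copies of $\alpha_p$. The group $\coh^1(K_v,\alpha_p)=K_v/K_v^p$ is not compact, and the groups $\coh^0$ and $\coh^2$ of finite group schemes over $K_v$ are finite. So the image of $\coh^1(\cH_v^\circ/\fm)$ in $\coh^1(K_v,A_p)$ is not compact. It is open, because $\coh^1(K_v,A_p^\et)$ is discrete. It therefore contains a subgroup of finite index of the image of the compact group $V_v/\fm$, and contains it with infinite index.

As $\cC_V$ is perfect, it follows that $\coh^1(\cC^\circ/\fm)$ is infinite and $\coh^2(\cC^\circ/\fm)$ is finite. So $\cC^\circ_\La$ has infinite rank in degree $1$ and finite rank in degree $2$. By Lemma \ref{l:selmer}, $X^\circ(A/L)$ has infinite rank.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{c:main}}]
(1) The image of $c^\circ$ under $\La\to\ZZ_p[[\Gamma_0]]$ is non-zero, by Lemma \ref{l:stick} with $G=1$.

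(2) The conductors of $\omega$ on $S$ tend to infinity with $m$. For $m\gg0$, Weierstrass preparation gives $\ord\omega(\cL_{A/L})=\mu+\lambda/(p^{m-1}(p-1))$, which is bounded. So the error in \eqref{e:interp} does not affect valuations. Only finitely many $L(A,\omega,1)$ vanish, and Tate's inequality between algebraic and analytic ranks bounds the rank in the tower.
\end{proof}

\section{Open questions}
\begin{enumerate}
\item Let $A$ be ordinary and $L\supset K_\infty^{(p)}$. Is $X^\circ(A/L)$ always torsion? Corollary \ref{c:main}(1) leaves this open when some non-ordinary places ramify and others do not. Theorem \ref{t:main} holds in either event.
\item If $A$ is not ordinary, Theorem \ref{t:main} says that both sides vanish, while Proposition \ref{p:finite} still gives a non-trivial formula at each finite layer. We do not know whether some other normalisation of the $L$-values has a non-zero limit.
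\end{enumerate}

\end{document}
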